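\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\bX}{\mathbf X}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
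\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\Avg}{Avg}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}

\title[Quadratic twists and the rank conjecture]{Non-vanishing of quadratic twists and the rank conjecture over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve over an arbitrary number field. Under a mild condition on its $2$-torsion and a necessary parity condition, we show that $X^{1-o(1)}$ of the quadratic characters of conductor up to $X$ give a twist of $E$ whose analytic rank and Mordell--Weil rank are both $0$. In particular, the rank conjecture of Birch and Swinnerton-Dyer holds for this many twists of $X_0(11)$ over $\Q(\sqrt[4]{2})$, and over every solvable Galois number field not containing $\sqrt{-11}$. No Euler system is used.
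\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Central values of $L$-functions are expected to detect rational points. The model case is the rank conjecture of Birch and Swinnerton-Dyer \cite{BSD}, by which the analytic rank and the Mordell--Weil rank of an elliptic curve over a number field should agree. Over $\Q$, Kolyvagin's theorem \cite{Kol} combines with non-vanishing results \cite{BFH,MM} to show that every elliptic curve has infinitely many quadratic twists for which both ranks are $0$. The link between the two ranks comes from special points on modular curves. Over a field such as $\Q(\sqrt[4]{2})$ the group $\mathrm{GL}_2$ has no Shimura variety, and this link is missing.

Here we extend the statement about twists to number fields of any signature. An elliptic curve $E$ over a number field $K$ is \emph{modular} if some cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A_K)$ corresponds to it at every place. We call $E$ \emph{admissible} if one of the following holds.
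\begin{enumerate}
\item[(i)] $\Gal(K(E[2])/K)\simeq S_3$.
\item[(ii)] $E$ has a model $y^2=x(x^2+ax+b)$ in which none of $b$, $a^2-4b$, $b(a^2-4b)$ is a square in $K$.
\item[(iii)] $K$ has a real place, and either $E(K)[2]=0$, or $E[2]\subset E(K)$ and $E$ has no cyclic $4$-isogeny over $K$.
\end{enumerate}
All $L$-functions are normalized to have central point $\frac12$.

\begin{theorem}[Twists with both ranks $0$]\label{thm:elliptic}
Let $E$ be an admissible modular elliptic curve over a number field $K$. Suppose that some quadratic twist of $E$ has root number $+1$ and even $2^\infty$-Selmer corank. Then for large $X$ there are $\gg X/(\log X)^5$ quadratic characters $\chi$ of $K$, with conductor of norm at most $X$, such that
\[
L(1/2,E^\chi)\neq0,\qquad \#E^\chi(K)<\infty,\qquad \#\Sha(E^\chi/K)[2^\infty]<\infty .
\]
\end{theorem}

The parity hypothesis is necessary for the existence of even one such $\chi$. It can be verified, along with modularity, for base changes from $\Q$.

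\begin{corollary}[Solvable fields]\label{cor:solvable}
Let $E$ be an elliptic curve over $\Q$ with non-integral $j$-invariant and $\Gal(\Q(E[2])/\Q)\simeq S_3$, and let $K$ be a number field with $K\cap\Q(E[2])=\Q$. Suppose either that $K/\Q$ is Galois and solvable, or that $K/\Q$ is a tower of cyclic extensions and $K$ has an automorphism of order $2$. Then the conclusion of Theorem \ref{thm:elliptic} holds for $E$ over $K$.
\end{corollary}

The curves in Corollary \ref{cor:solvable} have no complex multiplication. The case $E=X_0(11)$ gives the examples in the abstract. Both results follow from the next one, in which the $L$-function need not be related to the curve.

\begin{theorem}[Non-vanishing with finite Selmer group]\label{thm:main}
Let $K$ be a number field, and let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A_K)$ which is tempered at every place and has root number $+1$. Let $E$ be an admissible elliptic curve over $K$ of even $2^\infty$-Selmer corank. Then for large $X$ there are $\gg X/(\log X)^5$ quadratic characters $\chi$, with conductor of norm at most $X$, such that $L(1/2,\pi\otimes\chi)\ne0$ and $\Sel_{2^\infty}(E^\chi)$ is finite.
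\end{theorem}

\begin{remark}
We do not prove that $L(1/2,E^\chi)\neq0$ implies rank $0$, nor the converse. We show that the two properties often hold together. The constants are ineffective.
\end{remark}

\subsection{Related works}

\subsubsection{The rank conjecture}

Over $\Q$ much more than Theorem \ref{thm:elliptic} is now available. Smith's work on Selmer groups and the recent $2$-converse theorems \cite{OAI,BT} give the rank conjecture for almost all quadratic twists. Over totally real fields, Kolyvagin's theorem has been extended in many cases using Shimura curves \cite{Zha,Nek}. For curves with complex multiplication the subject begins with Coates and Wiles \cite{CW}, and over imaginary quadratic fields there are conditional results of Loeffler and Zerbes \cite{LZ}. Over other fields, a twist which comes from a proper subfield can sometimes be treated by factoring its $L$-function into Artin twists, as in \cite{BDR}. Such twists account for only $O(X^{1/2})$ of the characters in Theorem \ref{thm:elliptic}.

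Over a general number field, the two ranks have been studied separately. Friedberg and Hoffstein \cite{FH} found infinitely many twists of analytic rank $0$, and Mazur and Rubin \cite{MR} found many twists of Mordell--Weil rank $0$. Smith \cite{SmiI,SmiII} proved that almost all twists of an admissible curve have $2^\infty$-Selmer corank at most $1$. These results do not combine, since the non-vanishing twists produced analytically may have density zero. To our knowledge, Theorem \ref{thm:elliptic} is the first result which makes the two sets of twists meet over an arbitrary base field.

\subsubsection{Moments and transference}

Our analytic input is a number field version of the second moment bound of Li \cite{Li}, which builds on \cite{HB,Sou,SY}. We prove it in Section \ref{sec:mean}, using Li's device of enlarging the family by prime squares. The amplified first moment is in the style of Rudnick and Soundararajan \cite{RuS}, and truncated Euler products are used as mollifiers by Radziwi\l\l{} and Soundararajan \cite{RaS}.

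The main new ingredient is that Smith's density bound survives amplification. We deduce this from a structural property of Selmer groups, Proposition \ref{prop:arity}. Its proof uses presentations of Galois groups in the manner of Koch \cite{Koc}, and the invariants that appear are relatives of the arithmetic Milnor numbers \cite{Mor}. The deduction uses box norms and a pseudorandom weight, as in the work of Gowers \cite{Gow} and of Green and Tao \cite{GT}.

\subsection{Results on moments}

Fix $\pi$ and $E$ as in Theorem \ref{thm:main}. Let $S$ be a finite set of places containing those above $2$ and $\infty$ and those where $K/\Q$, $\pi$ or $E$ is ramified, and such that the ring $\cO$ of $S$-integers is a principal ideal domain. Write $|\fn|$ for the norm of an ideal of $\cO$, $\lambda(\fn)$ for the Hecke eigenvalues of $\pi$, and $\chi_d(\fn)=(\frac d\fn)$ for the quadratic residue symbol.

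Let $\cF$ be the set of squarefree $d\in\cO$, modulo squares of units, which are squares in $K_v$ for all $v\in S$. For $d\in\cF$ the conductor of $\chi_d$ has norm $|d|:=|d\cO|$. We write $E^d$ for the twist by $\chi_d$, and $L(d):=L^S(1/2,\pi\otimes\chi_d)$, where $L^S$ omits the Euler factors in $S$. Fix a smooth non-zero $F\ge0$ supported in $[1,2]$, and put
\[
\cS(f):=\frac1X\sum_{d\in\cF}f(d)F\Big(\frac{|d|}X\Big),\qquad \|f\|_q:=\cS(|f|^q)^{1/q}.
\]

Let $k$ be a large integer. Define parameters by
\begin{gather*}
\theta:=2^{-k-6},\qquad z:=X^\theta,\qquad z_1:=X^{\theta^{2/3}},\\
\log\log y:=(\log\log X)^{1/2},\qquad J:=\lceil(\log\log X)^2\rceil,\qquad \cL:=\frac{\log X}{\log y}.
\end{gather*}
We use three Dirichlet polynomials, which involve disjoint sets of primes:
\begin{gather*}
M(d):=\sum_{\substack{I\subset\{\fp\,:\,|\fp|\le y\}\\ \#I\le J}}\ \prod_{\fp\in I}\Big(-\frac{\lambda(\fp)\chi_d(\fp)}{|\fp|^{1/2}}+\frac{\chi_d(\fp)^2}{|\fp|}\Big),\qquad
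A(d):=\sum_{\substack{|\fa|\le z\\ \fp\mid\fa\Rightarrow|\fp|>y}}\frac{\mu^2(\fa)\lambda(\fa)\chi_d(\fa)}{|\fa|^{1/2}},\\
R(d):=2-\frac1\ell\sum_{z<|\fp|\le z_1}\frac{\lambda(\fp)\chi_d(\fp)}{|\fp|^{1/2}},\qquad\text{where}\quad \ell:=\sum_{z<|\fp|\le z_1}\frac{\lambda(\fp)^2}{|\fp|}.
\end{gather*}
In the next three statements, $X$ is large in terms of $k$ and the implied constants are independent of $k$.

\begin{prop}\label{prop:first}
We have $\cS(LMAR)\gg\theta\cL$.
\end{prop}

\begin{prop}\label{prop:second}
We have $\|L\|_2^2\ll\log X$. Moreover, $L=L_1+L_2+L_3$ on $\cF$, where
\[
\|L_1MR\|_2^2\ll\frac{\cL}k,\qquad \|L_2M\|_2^2\ll\theta^{3/5}\cL,\qquad \|L_3\|_2\ll J\log y .
\]
\end{prop}

\begin{prop}\label{prop:transfer}
There is a set $V_k\subset\cF$, containing every $d\in\cF$ for which $\Sel_{2^\infty}(E^d)$ is infinite, such that $\|A\one_{V_k}\|_2^2\ll\theta^2\cL$.
\end{prop}

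These are proved in Sections \ref{sec:first}, \ref{sec:second} and \ref{sec:transfer}, and combined in Section \ref{sec:final}.

\section{Conventions}

Implied constants, and the constant $C$ (which may change from line to line), can depend on $K$, $\pi$, $E$, $S$ and the smooth weight in use. Dependence on $k$ is indicated by a subscript. Terms $o(\cdot)$ refer to $X\to\infty$ with $k$ fixed. Note that $J\log y=(\log X)^{o(1)}$ and $\cL=(\log X)^{1-o(1)}$, while $\log y$ exceeds every fixed power of $\log\log X$.

Ideals are non-zero ideals of $\cO$, and we fix a generator $\varpi_\fp$ of each prime $\fp$. On $K_S:=\prod_{v\in S}K_v$ put $|x|:=\prod_v|x|_v$. Let $\cD:=(\cO\setminus\{0\})/\cO^{\times2}$, which has $O(X)$ elements of norm at most $X$, and let $\cD^\flat$ be the set of its squarefree elements. Each $h\in\cD$ equals $\alpha^2h_0$ for a unique ideal $\alpha\cO$ and a unique $h_0\in\cD^\flat$.

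Temperedness gives $|\lambda(\fp^j)|\le j+1$. Together with the simple pole of $L^S(s,\pi\times\pi)$, this implies
\begin{equation}\label{eq:mertens}
\sum_{|\fp|\le x}\frac{\lambda(\fp)^2}{|\fp|}=\log\log x+O(1),\qquad\text{so that}\quad \ell\asymp k .
\end{equation}

Let $\bX(\fp)$ be independent random variables, equal to $0$ with probability $1/|\fp|$ and otherwise equal to $\pm1$ with equal probabilities. Extend $\bX$ completely multiplicatively. If $f(d)$ is given as a series in the symbols $\chi_d(\fn)$, then $\EE f$ denotes its expectation after $\chi_d$ is replaced by $\bX$. A \emph{polynomial} is a finite sum $Q(d)=\sum_\fl q(\fl)\chi_d(\fl)$, and its \emph{size} is $[Q]:=\sum_\fl|q(\fl)||\fl|^5$. Size is submultiplicative, and
\begin{equation}\label{eq:sizes}
[M]\le y^{11J},\qquad [A]\ll z^6,\qquad [R]\ll z_1^6 .
\end{equation}
We take $k$ so large that $[MAR]\le X^{1/50}$.

\section{Overview of the argument}

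This section is only a sketch. Until \S\ref{sub:small} we ignore $M$ and factors of $\log y$.

\subsection{Amplification}

The twists with infinite Selmer group have density zero, but so do the twists that are expected to dominate the moments of $L(d)$. We therefore change the measure. One has $\cS(LA)\asymp\|A\|_2^2\asymp\theta\log X$ and $\|L\|_2^2\ll\log X$. By Cauchy--Schwarz, $L$ cannot be supported on a set which carries less than a small multiple of $\theta$ of the total mass of $A^2$.

\subsection{Transference}

Let $V_k$ be the set of twists whose $2^k$-Selmer group has an element of order $2^k$. By Smith's theorem it has density $O(2^{-k})$. We show that membership in $V_k$ is decided by invariants which involve only $k+1$ prime factors of $d$ at a time. If we vary $k+2$ prime factors, then $\one_{V_k}$ is a combination of products of functions that each omit a variable. Such products do not correlate with a function of small box norm. We can compute the box norm of the oscillating part of $A^2$ when $\theta\ll2^{-k}$. Hence $V_k$ carries a proportion $O(2^{-k})$ of the mass of $A^2$.

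\subsection{Gaining a factor of $k$}

Since $\theta\asymp2^{-k}$, the two steps above miss by a constant. The polynomial $R$ repairs this. The prime sum in $R$ has mean about $\ell$ under the weight $L$, and mean about $2\ell$ with variance $O(\ell)$ under the weight $L^2$. Thus $R$ preserves the first moment and divides the second moment by about $k$. We can only insert $R$ into the second moment of a truncation $L_1$ of $L$. The rest of $L$ is small enough to be treated without it.

\subsection{Small primes and limitations}\label{sub:small}

The number of products making up $\one_{V_k}$ is $\exp((\log\log X)^{O_k(1)})$. To beat this, $A$ must avoid the primes up to $y$, and $M$ removes the same primes from $L$. Because the weight $A^2$ is concentrated on a thin set, the method does not give a positive proportion of twists.

\section{Preliminaries}

\subsection{Hecke characters}

Fix a compact open subgroup $U$ of $\prod_{v\in S,\,v\nmid\infty}K_v^\times$ consisting of squares. Then $\mathcal H:=K_S^\times/\cO^\times U$ is the product of $\R$ and a compact abelian Lie group. Let $\Omega$ be its unitary dual. Each $\eta\in\Omega$ is a Hecke character of bounded conductor, unramified outside $S$, via $\eta(n\cO):=\eta(n)$.

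Let $\|\eta\|$ be $1$ plus the Euclidean norm of the differential of $\eta$. Then $\|\eta\xi\|\le\|\eta\|\|\xi\|$ and $\int_\Omega\|\xi\|^{-C}d\xi<\infty$, and the analytic conductor of $\eta$ is $O(\|\eta\|^C)$. For $\tau\in\R$ we write $\eta_\tau:=\eta|\cdot|^{-i\tau}$.

\subsection{Poisson summation}

A \emph{weight} is a function on $K_S^\times$ of the form $\Psi(x)=F_1(|x|)$ or $\Psi(x)=F_1(|x|)\one_{x\in K_S^{\times2}}$, where $0\neq F_1\in C_c^\infty(0,\infty)$ is non-negative. Choose $t\in K_S^{\times2}$ with $|t|=X$ and put
\[
\langle f\rangle_X:=\frac1X\sum_{d\in\cD}\Psi(d/t)f(d).
\]
Following \cite[Lemma 2.3]{Sou}, for $h=\alpha^2h_0\in\cD$ let $g(h,\fn)$ be multiplicative in $\fn$, with
\[
g(h,\fp^j):=\begin{cases}
\#(\cO/\fp^j)^\times&\text{if $j\le v_\fp(h)$ is even},\\
-|\fp|^{j-1}&\text{if $j=v_\fp(h)+1$ is even},\\
\chi_{h_0}(\fp)|\fp|^{j-1/2}&\text{if $j=v_\fp(h)+1$ is odd},\\
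0&\text{otherwise}.
\end{cases}
\]

\begin{lemma}\label{lem:poisson}
Let $\Psi$ be a weight, and choose $\sigma=\sigma(h)\in\{\frac12,4\}$ for each $h\in\cD$. There are a constant $c_\Psi>0$ and functions $\kappa(h,\xi)$, independent of $\fn$, such that
\[
\langle\chi_d(\fn)\rangle_X=c_\Psi\EE\bX(\fn)+\sum_{h\in\cD}\frac{g(h,\fn)}{|\fn|}\Big(\frac{|\fn|}{X|h|}\Big)^{\sigma}\int_\Omega\kappa(h,\xi)\xi(\fn)\,d\xi .
\]
For every $\nu$ we have $\kappa(h,\xi)\ll_\nu\|\xi\|^{-\nu}$, uniformly in $h$ and $X$.
\end{lemma}

\begin{proof}
By a partition of unity, $\Psi(x)=\sum_{u\in\cO^{\times2}}\Phi(ux)$ for some smooth $U$-invariant $\Phi\ge0$ with compact support in $K_S^\times$. Let $\prod_v\psi_v$ be the standard character of $\mathbb A_K/K$. The lattice $\cO\subset K_S$ is self-dual for $\psi_S:=\prod_{v\in S}\psi_v$. Hence for $\fn=n\cO$,
\[
\langle\chi_d(\fn)\rangle_X=\frac1{|\fn|}\sum_{h\in\cO}\widehat\Phi\Big(\frac{ht}n\Big)\sum_{x\bmod\fn}\Big(\frac x\fn\Big)\psi_S\Big(\frac{hx}n\Big).
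\]
The term $h=0$ is the main term, with $c_\Psi=\widehat\Phi(0)$.

For $h\ne0$, the inner sum is the product over $\fp^j\,\|\,\fn$ of $\sum_{x\bmod\fp^j}(\frac x\fp)^j\psi_\fp(-hx/n)$. By orthogonality, this local sum equals $g(h,\fp^j)$ unless $j=v_\fp(h)+1$ is odd. In that case it equals $|\fp|^{j-1/2}\gamma_\fp(-h/n)=g(h,\fp^j)\gamma_\fp(-n)$, where $\gamma_v(a)$ is the Weil index of $x\mapsto\psi_v(ax^2)$. Now $\gamma_\fp(-n)=1$ when $v_\fp(n)$ is even, and $\prod_v\gamma_v(-n)=1$ by \cite{Wei}. So the inner sum is $\gamma(n)g(h,\fn)$, where $\gamma(n):=\prod_{v\in S}\gamma_v(-n)^{-1}$ is a function of modulus $1$ on $K_S^\times/K_S^{\times2}$.

Group the $h$ into classes in $\cD$, and average over the choice of generator $n$. This gives the formula of the lemma with the integral replaced by
\[
f_h(n):=\Big|\frac{ht}n\Big|^\sigma\Avg_{u\in\cO^\times/\cO^{\times2}}\gamma(un)\sum_{u'\in\cO^{\times2}}\widehat\Phi\Big(\frac{u'ht}{un}\Big),
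\]
which is a smooth function on $\mathcal H$. All invariant derivatives of $|x|^\sigma\widehat\Phi(x)$ are integrable on $K_S^\times$, since $\sigma>0$. Hence each invariant derivative of $f_h$ has $L^1$ norm bounded independently of $h$ and $t$. Fourier inversion on $\mathcal H$ finishes the proof.
\end{proof}

Taking $\sigma=4$ and using $|g(h,\fn)|\le|\fn|$, we obtain for every polynomial $Q$ and $X\geq1$ that
\begin{equation}\label{eq:short}
\langle Q\rangle_X=c_\Psi\EE Q+O([Q]X^{-2}).
\end{equation}

\subsection{$L$-functions}

For $d\in\cD$ and $\eta\in\Omega$ put
\[
L_d(s,\eta):=\sum_\fn\frac{\lambda(\fn)\eta(\fn)\chi_d(\fn)}{|\fn|^{1/2+s}},\qquad Z(s,\eta):=L^S(1+2s,\Sym^2\pi\otimes\eta^2).
\]
We omit $\eta$ from the notation when it is trivial. The first function is entire. By \cite{GJ}, $\Sym^2\pi$ is an isobaric sum of cuspidal representations, and its constituents of degree $1$ are distinct non-trivial quadratic characters. Thus $Z(s,\eta)$ has at most one pole $s_\eta$, which is simple and purely imaginary. Put
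\[
\rho_\eta(s):=\frac{s-s_\eta}{s-s_\eta+10}
\]
if the pole exists, and $\rho_\eta:=1$ otherwise. Then $\rho_1=1$ and $\rho_{\eta_\tau}(s)=\rho_\eta(s+i\tau)$. Since $s_{\bar\eta}=-s_\eta$, both $\rho_\eta(s)$ and $\rho_\eta(-s)/\rho_{\bar\eta}(s)$ are holomorphic and bounded for $|\Re s|\le5$. Also $Z(0)>0$.

Call a function of $s$ and $\eta$ \emph{moderate} in a closed strip if it is holomorphic in $s$ and $O((\|\eta\|(1+|s|))^C)$ there.

\begin{lemma}\label{lem:L}\leavevmode
\begin{enumerate}
\item[(i)] The functions $\rho_\eta(s)Z(s,\eta)$ and $sL^S(1+s,\pi\times\pi)$ are moderate for $-\frac14\le\Re s\le2$.
\item[(ii)] The functions $(\rho_\eta(s)Z(s,\eta))^{-1}$ and $L^S(1+s,\pi\times\pi\otimes\eta)^{-1}$, and their first four derivatives, are moderate for $0\le\Re s\le2$.
\item[(iii)] For $d\in\cD^\flat$ we have $L_d(s,\eta)=|d|^{-2s}\gamma_d(s,\eta)L_d(-s,\bar\eta)$. Uniformly in $d$, the function $\gamma_d$ is moderate for $|\Re s|\le\frac14$, and $L_d/|d|$ is moderate for $0\le\Re s\le2$.
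\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the convexity bound. Part (iii) follows from the functional equation, temperedness, Stirling's formula and convexity. For (ii) we use Harcos and Thorner \cite[Theorems 1.1 and 2.2]{HT}. They show that for each $\varepsilon>0$ there is $c>0$ such that, for every unitary Hecke character $\xi$ of analytic conductor $q$, both $L(\sigma,\pi\times\pi\otimes\xi)$ and $L(\sigma,\Sym^2\pi\otimes\xi)$ (the latter with its pole removed) have modulus at least $cq^{-\varepsilon}$ for $\sigma\ge1-cq^{-\varepsilon}$. Imaginary shifts can be absorbed into $\xi$, and the Euler factors in $S$ are bounded in this region. Cauchy's formula now gives (ii).
\end{proof}

Given $\eta_1,\eta_2\in\Omega$, define
\[
D(s_1,s_2):=L^S(1+s_1+s_2,\pi\times\pi\otimes\eta_1\eta_2)\,Z(s_1,\eta_1)Z(s_2,\eta_2).
\]
In the variables $x_j:=\eta_j(\fp)|\fp|^{-1/2-s_j}$, its Euler factor is
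\begin{equation}\label{eq:Dp}
D_\fp=1+\lambda(\fp^2)(x_1^2+x_2^2)+\lambda(\fp)^2x_1x_2+(\text{terms of degree}\ge4).
\end{equation}
Comparing terms of degree $2$ shows that
\begin{equation}\label{eq:model}
\EE[L_d(s_1,\eta_1)L_d(s_2,\eta_2)]=D(s_1,s_2)\prod_\fp\big(1+O(|\fp|^{-3/2})\big).
\end{equation}
This identity holds for $\Re s_j>\frac12$. The factors of the last product are holomorphic, with the stated bound, for $\Re s_j\ge-\frac1{10}$.

\subsection{Separation of variables}

Put $w_\eta(s):=\rho_\eta(s)e^{s^2}$, and for $N>0$ define
\begin{equation}\label{eq:B}
B_d(\eta,N):=\frac1{2\pi i}\int_{(0)}L_d(s,\eta)w_\eta(s)N^s\,ds=\sum_\fn\frac{\lambda(\fn)\eta(\fn)\chi_d(\fn)}{|\fn|^{1/2}}W_\eta\Big(\frac{|\fn|}N\Big).
\end{equation}
Here $W_\eta$ is the inverse Mellin transform of $w_\eta$, so $W_\eta(x)\ll\min(x^5,x^{-5})$. The complex conjugate of $B_d(\eta,N)$ is $B_d(\bar\eta,N)$.

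\begin{lemma}\label{lem:sep}
Suppose that $\phi$, $\phi'$, $\phi''$ are $O(e^{-|t|/2})$ on $\R$. Then
\[
\int_\R L_d(it,\eta)\rho_\eta(it)\phi(t)N^{it}\,dt\ll\iint_{\R^2}|B_d(\eta_\tau,Ne^u)|\frac{e^{-|\tau|/2}}{1+u^2}\,du\,d\tau .
\]
If $\phi$ is holomorphic and $O(e^{-|t|/2})$ for $|\Im t|\le\frac14$, then $(1+u^2)^{-1}$ may be replaced by $e^{-|u|/4}$. A double integral with test function $\phi(t_1,t_2)$ is bounded by the product of two such expressions, provided that the derivatives of $\phi$ of order at most $2$ in each variable are $O(e^{-(|t_1|+|t_2|)/2})$.
\end{lemma}

\begin{proof}
Write $\phi(t)e^{-(t-\tau)^2}=\int c(u,\tau)e^{iut}du$. Integrating by parts twice gives $c(u,\tau)\ll e^{-|\tau|/2}(1+u^2)^{-1}$. In the holomorphic case a contour shift gives $c(u,\tau)\ll e^{-|\tau|/2-|u|/4}$. Now
\[
\phi(t)=\sqrt{2/\pi}\iint c(u,\tau)e^{iut}e^{-(t-\tau)^2}du\,d\tau,
\]
and the test function $e^{iut}e^{-(t-\tau)^2}$ contributes $2\pi(Ne^u)^{i\tau}B_d(\eta_\tau,Ne^u)$. For two variables, do this in each of them.
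\end{proof}

\section{Mean values of twisted sums}\label{sec:mean}

Part (i) below extends the key estimate of Li \cite{Li} to number fields.

\begin{prop}\label{prop:mean}
Uniformly for $X\ge1$, $N,N_1,N_2>0$ and polynomials $Q$, we have
\begin{enumerate}
\item[(i)] $\sum_{d\in\cD^\flat,\,|d|\le X}|B_d(N)|^2\ll X$,
\item[(ii)] $\langle QB_d(N_1)B_d(N_2)\rangle_X=c_\Psi\EE[QB_d(N_1)B_d(N_2)]+O\big([Q](N_1N_2)^{1/2}/X\big)$,
\item[(iii)] $\langle QB_d(N)\rangle_X=c_\Psi\EE[QB_d(N)]+O\big([Q]N^{1/2}/X\big)$.
\end{enumerate}
\end{prop}

Let $X_0\ge1$ and $\Delta(X):=X(1+X/X_0)^2$. For a large constant $\nu$, let $\Lambda$ be the least number such that
\begin{equation}\label{eq:Lambda}
\sum_{d\in\cD^\flat,\ |d|\le X}|B_d(\eta,N)|^2\le\Lambda\Delta(X)\|\eta\|^\nu\qquad\text{for all $X,N>0$ and $\eta\in\Omega$}.
\end{equation}
It is finite by Lemma \ref{lem:L}(iii). We will bound it independently of $X_0$. In this section implied constants may depend on $\nu$ but not on $X_0$, and $\beta$ is a large constant independent of $\nu$.

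\subsection{The non-zero frequencies}

\begin{lemma}\label{lem:off}
Let $f(d):=\chi_d(\fl)B_d(\eta,N_1)B_d(\bar\eta,N_2)$ and $H_0:=N_1N_2/X$. Then
\[
\langle f\rangle_X=c_\Psi\EE f+O\big(\Lambda|\fl|^5(N_1N_2)^{-1/2}\Delta(H_0)\|\eta\|^{\nu+\beta}\big).
\]
\end{lemma}

\begin{proof}
Insert the series \eqref{eq:B} and apply Lemma \ref{lem:poisson} to $\fn=\fl\fn_1\fn_2$, with $\sigma=\frac12$ for $|h|\le H_0$ and $\sigma=4$ otherwise. Everything converges absolutely. By Mellin inversion,
\begin{equation}\label{eq:off}
\langle f\rangle_X-c_\Psi\EE f=\frac1{(N_1N_2)^{1/2}}\sum_{h\in\cD}|\fl|^{\sigma-1/2}\Big(\frac{H_0}{|h|}\Big)^\sigma\int_\Omega\kappa(h,\xi)\xi(\fl)I(h,\xi)\,d\xi .
\end{equation}
Here, with $\eta_1:=\eta\xi$ and $\eta_2:=\bar\eta\xi$,
\begin{gather*}
I(h,\xi):=\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}G_h(s_1,s_2)\,w_\eta(s_1+\sigma-\tfrac12)w_{\bar\eta}(s_2+\sigma-\tfrac12)N_1^{s_1}N_2^{s_2}\,ds_1ds_2,\\
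G_h(s_1,s_2):=\sum_{\fn_1,\fn_2}\frac{\lambda(\fn_1)\eta_1(\fn_1)\lambda(\fn_2)\eta_2(\fn_2)}{|\fn_1|^{1/2+s_1}|\fn_2|^{1/2+s_2}}\cdot\frac{g(h,\fl\fn_1\fn_2)}{|\fl\fn_1\fn_2|^{1/2}}.
\end{gather*}
Write $h=\alpha^2h_0$, and define an Euler product $G_h^*$ by
\[
G_h(s_1,s_2)=\frac{L_{h_0}(s_1,\eta_1)L_{h_0}(s_2,\eta_2)}{D(s_1,s_2)}\,G_h^*(s_1,s_2).
\]

Suppose first that $\fp\nmid\alpha\fl$. The Euler factor of $G_h$ is then
\[
\begin{cases}
1+\chi_{h_0}(\fp)\lambda(\fp)(x_1+x_2)&\text{if }\fp\nmid h_0,\\
1-\lambda(\fp^2)(x_1^2+x_2^2)-\lambda(\fp)^2x_1x_2&\text{if }\fp\mid h_0.
\end{cases}
\]
In both cases, \eqref{eq:Dp} and $\lambda(\fp^2)=\lambda(\fp)^2-1$ show that the Euler factor of $G_h^*$ has no terms of degree $1$ or $2$. Its coefficients grow polynomially in the degree, so its terms have absolute sum $1+O(|\fp|^{-3/2})$ when $\Re s_j=0$. If $\fp\mid\alpha\fl$, then the Euler factor of $G_h$ has degree at most $2v_\fp(\alpha)+2$, and the corresponding absolute sum for $G_h^*$ is $O(|\fp|^{v_\fp(\fl)/2}(v_\fp(\alpha)+1)^4)$. These bounds hold term by term, uniformly in $h_0$. Hence the coefficient of $|\fr_1|^{-s_1}|\fr_2|^{-s_2}$ in $G_h^*$ is bounded by a number $b_\alpha(\fr_1,\fr_2)$ independent of $h_0$, where
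\[
\sum_{\fr_1,\fr_2}b_\alpha(\fr_1,\fr_2)\ll|\fl||\alpha|^{1/2}.
\]

Move both contours to $\Re s_j=0$ and expand $G_h^*$. By Lemma \ref{lem:L}(ii), we may apply Lemma \ref{lem:sep} to the test function
\[
\frac{w_\eta(it_1+\sigma-\frac12)w_{\bar\eta}(it_2+\sigma-\frac12)}{\rho_{\eta_1}(it_1)\rho_{\eta_2}(it_2)D(it_1,it_2)}
\]
at the cost of a factor $(\|\eta\|\|\xi\|)^\beta$. This gives
\[
I(h,\xi)\ll(\|\eta\|\|\xi\|)^\beta\sum_{\fr_1,\fr_2}b_\alpha(\fr_1,\fr_2)\prod_{j=1}^2\iint\Big|B_{h_0}\Big((\eta_j)_\tau,\frac{N_je^u}{|\fr_j|}\Big)\Big|\frac{e^{-|\tau|/2}}{1+u^2}\,du\,d\tau .
\]
Apply Cauchy--Schwarz in $h_0$ and then \eqref{eq:Lambda}. For any $H>0$ we get
\[
\sum_{|h|\le H}|I(h,\xi)|\ll\Lambda|\fl|(\|\eta\|\|\xi\|)^{\nu+\beta}\sum_\alpha|\alpha|^{1/2}\Delta\Big(\frac H{|\alpha|^2}\Big)\ll\Lambda|\fl|(\|\eta\|\|\xi\|)^{\nu+\beta}\Delta(H).
\]
Finally, $(H_0/H)^{1/2}\Delta(H)\le(H/H_0)^{1/2}\Delta(H_0)$ for $H\le H_0$, and $(H_0/H)^4\Delta(H)\le(H_0/H)\Delta(H_0)$ for $H\geq H_0$. Summing dyadically in \eqref{eq:off} and using the rapid decay of $\kappa$ proves the lemma.
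\end{proof}

We also need the bound
\begin{equation}\label{eq:diag}
\EE|B_d(\eta,N)|^2\ll\|\eta\|^\beta .
\end{equation}
The left side is the integral of \eqref{eq:model}, with $(\eta_1,\eta_2)=(\eta,\bar\eta)$, against $w_\eta(s_1)w_{\bar\eta}(s_2)N^{s_1+s_2}$ over $\Re s_j=1$. This gives \eqref{eq:diag} at once if $N\le1$. If $N>1$, move to $\Re s_2=\frac1{20}$ and then to $\Re s_1=-\frac1{10}$. By Lemma \ref{lem:L}(i), the only pole crossed is the simple pole $s_1=-s_2$. Its residue is independent of $N$ and contributes $O(\|\eta\|^\beta)$. The remaining integral is $O(\|\eta\|^\beta N^{-1/20})$.

\subsection{Closing the recursion}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Let $\mathcal B(\eta,N)$ be the sum of $|B_d(\eta,N)|^2$ over $d\in\cD^\flat$ with $X/2<|d|\le X$. Put $\Theta:=\Lambda\Delta(X)\|\eta\|^\nu$, and let $P$ be large.

Suppose first that $N\le XP^{1/2}$. For a prime with $P<|\fp|\le2P$, replacing $d$ by $d\varpi_\fp^2$ removes the Euler factor of $L_d$ at $\fp$. Therefore
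\[
|B_d(\eta,N)|\le|B_{d\varpi_\fp^2}(\eta,N)|+2P^{-1/2}|B_d(\eta,N/|\fp|)|+P^{-1}|B_d(\eta,N/|\fp|^2)|.
\]
Square this, sum over $d$, and average over the $\gg P/\log P$ choices of $\fp$. The elements $d\varpi_\fp^2\in\cD$ are distinct. So with a fixed weight which is at least $1$ for $\frac12\le|x|\le4$,
\[
\mathcal B(\eta,N)\ll\frac{\log P}P\cdot XP^2\,\big\langle|B_d(\eta,N)|^2\big\rangle_{XP^2}+\frac\Theta P .
\]
Apply \eqref{eq:diag} and Lemma \ref{lem:off}. Here $H_0=N^2/(XP^2)\le X$, so $XP^2N^{-1}\Delta(H_0)\le(N/X)\Delta(X)\le P^{1/2}\Delta(X)$. We conclude that
\begin{equation}\label{eq:step1}
\mathcal B(\eta,N)\ll\|\eta\|^\beta(XP^2+P^{-1/3}\Theta)\qquad\text{for }N\le XP^{1/2}.
\end{equation}

Now suppose that $N>X$. By Lemma \ref{lem:L}(iii),
\begin{gather*}
B_d(\eta,N)=\frac1{2\pi}\int_\R L_d(it,\bar\eta)\rho_{\bar\eta}(it)\phi_d(t)\Big(\frac{X^2}N\Big)^{it}dt,\\
\text{where}\quad\phi_d(t):=\gamma_d(-it,\eta)\Big(\frac{|d|}X\Big)^{2it}\frac{\rho_\eta(-it)}{\rho_{\bar\eta}(it)}e^{-t^2}.
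\end{gather*}
The holomorphic case of Lemma \ref{lem:sep} and Minkowski's inequality give
\[
\mathcal B(\eta,N)^{1/2}\ll\|\eta\|^\beta\iint\mathcal B\big((\bar\eta)_\tau,e^uX^2/N\big)^{1/2}e^{-|\tau|/2-|u|/4}\,du\,d\tau .
\]
Use \eqref{eq:step1} when $e^u\le P^{1/2}$, and \eqref{eq:Lambda} otherwise. Then for all $N>0$,
\[
\mathcal B(\eta,N)\ll\|\eta\|^{3\beta}(XP^2+P^{-1/4}\Theta).
\]

Take $\nu:=27\beta$ and $P:=(P_0\|\eta\|^{3\beta})^4$, and sum dyadically over $X$. By the minimality of $\Lambda$ we obtain $\Lambda\le C(P_0^8+\Lambda/P_0)$. Since $\Lambda$ is finite, a large constant $P_0$ gives $\Lambda\ll1$. Letting $X_0\to\infty$ in \eqref{eq:Lambda} and Lemma \ref{lem:off} proves (i) and (ii).

For (iii), repeat the proof of Lemma \ref{lem:off} without the variable $\fn_2$. That is, put $N_2=1$ and $x_2=0$, so that $D$ becomes $Z(s_1,\xi)$, and apply Cauchy--Schwarz in $h_0$ against the constant function.
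\end{proof}

\section{Second moment bounds}\label{sec:second}

From now on $\langle f\rangle$ means $\langle f\rangle_X$ for $\Psi(x)=F(|x|)\one_{x\in K_S^{\times2}}$. Thus $\cS(f)=\langle\mu^2f\rangle$, and $\cS(f)\le\langle f\rangle$ for $f\ge0$.

\subsection{The three polynomials}

Let $\cA:=\sum_\fa\lambda(\fa)^2/|\fa|$, summed over the ideals appearing in $A$. We claim that
\begin{equation}\label{eq:cA}
\cA\asymp\theta\cL .
\end{equation}
The upper bound follows from \eqref{eq:mertens}. For the lower bound, consider all squarefree products $\fa$ of primes with $y<|\fp|\le z^{1/10}$, weighted by $\lambda(\fa)^2/|\fa|$. Their total weight is $\asymp\theta\cL$. The mean of $\log|\fa|$ is at most $\sum_{|\fp|\le z^{1/10}}4\log|\fp|/|\fp|\le\frac12\log z$, so at least half of the weight has $|\fa|\le z$.

Next let $u_\fp$ be the factor attached to $\fp$ in the definition of $M$, and let $M_\infty:=\prod_{|\fp|\le y}(1+u_\fp)$. Then $M$ is the sum of the coefficients of $\zeta^0,\dots,\zeta^J$ in $\prod_{|\fp|\le y}(1+\zeta u_\fp)$. Since $\EE|1+\zeta u_\fp|^4=1+O(1/|\fp|)$ for $|\zeta|\le2$, Cauchy's formula gives
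\begin{equation}\label{eq:Minf}
\EE M_\infty^4\ll(\log y)^C,\qquad \EE(M-M_\infty)^4\ll2^{-4J}(\log y)^C .
\end{equation}
Note that $2^{-J}$ is smaller than every power of $1/\log X$.

Expanding directly, we find $\EE A^2\le\cA$ and $\EE R^4\ll1$, and also
\[
\EE A^4\le\prod_{|\fp|\le z}\big(1+6\lambda(\fp)^2/|\fp|+16/|\fp|^2\big)\ll(\log X)^6 .
\]
By independence, \eqref{eq:sizes} and \eqref{eq:short},
\begin{equation}\label{eq:polys}
\begin{gathered}
\langle A^2R^4\rangle\ll\theta\cL,\qquad\langle(MAR)^2\rangle\le(\log X)^{1+o(1)},\\
\langle A^4\rangle+\langle(MAR)^4\rangle\le(\log X)^{6+o(1)}.
\end{gathered}
\end{equation}

\subsection{Decomposition of the central value}

Define
\[
T_N(d):=\int_0^NB_d(N')\frac{dN'}{N'}=\frac1{2\pi i}\int_{(1)}L_d(s)N^se^{s^2}\frac{ds}s .
\]
Integrating Proposition \ref{prop:mean} gives
\begin{align}
\langle QT_NT_{N'}\rangle_X&=c_\Psi\EE[QT_NT_{N'}]+O\big([Q](NN')^{1/2}/X\big),\label{eq:T2}\\
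\langle QT_N\rangle_X&=c_\Psi\EE[QT_N]+O\big([Q]N^{1/2}/X\big).\label{eq:T1}
\end{align}
For $N\le X$, the coefficient of $\chi_d(\fn)$ in $T_N$ is $O(|\lambda(\fn)||\fn|^{-1/2-1/\log X})$. Hence $\EE T_N^4\ll(\log X)^C$. We now fix
\begin{gather*}
N_1:=X/z_1^{20},\qquad N_2:=X/y^{100J},\\
L_1:=2T_{N_1},\qquad L_2:=2(T_{N_2}-T_{N_1}),\qquad L_3:=L-2T_{N_2}.
\end{gather*}

\begin{proof}[Proof of Proposition \ref{prop:second}]
For $d\in\cF$, the character $\chi_d$ is trivial at every place of $S$. The root number of $\pi\otimes\chi_d$ is therefore $\prod_{\fp\mid d}\chi_{d,\fp}(-1)=1$. If $q$ is the conductor in the functional equation of $\pi$, then
\[
L(d)=\frac2{2\pi i}\int_{(1)}L_d(s)|d|^s\gamma_0(s)e^{s^2}\frac{ds}s,\qquad\gamma_0(s):=q^{s/2}\prod_{v\in S}\frac{L(\frac12+s,\pi_v)}{L(\frac12,\pi_v)} .
\]
Since $\gamma_0(0)=1$, the integrand for $L(d)-2T_X(d)$ has no pole at $0$. Move it to $\Re s=0$. Lemma \ref{lem:sep} applies uniformly for $|d|\asymp X$, so Proposition \ref{prop:mean}(i) gives $\|L-2T_X\|_2\ll1$. It also gives $\|T_X-T_{N_2}\|_2\ll\log(X/N_2)$. This proves the bound for $L_3$.

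By \eqref{eq:sizes} and \eqref{eq:T2}, and then \eqref{eq:Minf} and H\"older's inequality,
\[
\langle(L_1MR)^2\rangle=c_\Psi\EE(L_1M_\infty R)^2+o(1),\qquad\langle(L_2M)^2\rangle=c_\Psi\EE(L_2M_\infty)^2+o(1).
\]
We write these expectations as double contour integrals over $s_j=(1+it_j)/\log X$, with $t_j\in\R$. Put $|s|:=|s_1|+|s_2|$ and $T:=1+|t_1|+|t_2|$, so that $|s|\asymp T/\log X$.

Let $\mathcal E(s_1,s_2)$ be the continuation of $\EE[L_d(s_1)L_d(s_2)M_\infty^2]$ to $\Re s_j>0$. By \eqref{eq:model}, it is $O(|D|\prod_{|\fp|\le y}|a_\fp|)$, where $a_\fp$ is its Euler factor divided by $D_\fp$. For $\Re s_j\ge-1/(4\log|\fp|)$, the function $a_\fp$ is holomorphic and equal to $1+O(1/|\fp|)$. At the origin the mollifier cancels the Euler factors exactly, so $a_\fp(0,0)=1/D_\fp(0,0)$. Thus for $\Re s_j\geq0$,
\[
a_\fp(s_1,s_2)=1-\frac{3\lambda(\fp)^2-2}{|\fp|}+O\Big(\frac{\min(1,|s|\log|\fp|)}{|\fp|}+\frac1{|\fp|^2}\Big).
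\]
By \eqref{eq:mertens} and Lemma \ref{lem:L}(i), on our contours we have
\begin{equation}\label{eq:Ebound}
\mathcal E(s_1,s_2)e^{s_1^2+s_2^2}\ll\frac{\cL}{1+|t_1+t_2|}\cdot
\begin{cases}1&\text{if }|s|\le1/\log y,\\(\log y)^C&\text{otherwise}.\end{cases}
\end{equation}
We will use that
\begin{equation}\label{eq:conv}
\iint_{\R^2}\frac{T^a\,dt_1dt_2}{(1+|t_1|)(1+|t_2|)(1+|t_1+t_2|)}<\infty\qquad\text{for }a<1,
\end{equation}
which holds because two of the factors in the denominator are always $\gg T$. In the region $|s|>1/\log y$ we have $T\gg\cL$. So this region contributes $O(\cL^{1/2}(\log y)^C)=o(\cL)$ to each integral below.

For $L_2$, we integrate \eqref{eq:Ebound} against $\prod_j(N_2^{s_j}-N_1^{s_j})\,ds_j/s_j$. Since
\[
N_2^{s_j}-N_1^{s_j}\ll\min(1,\theta^{2/3}T)\le(\theta^{2/3}T)^{9/20},
\]
we obtain $\EE(L_2M_\infty)^2\ll\theta^{3/5}\cL$ from \eqref{eq:conv}.

For $L_1$, inserting $R^2$ multiplies $\mathcal E$ by the mean of $R^2$ for a complex product measure. This measure weights the law of $\bX(\fp)$, for $z<|\fp|\le z_1$, by the Euler factor of $L_d(s_1)L_d(s_2)$, normalized to have total mass $1$. Under it, $\bX(\fp)$ has mean $\lambda(\fp)(x_1+x_2)+O(|\fp|^{-3/2})$ and variance $O(1)$. Hence the multiplier is
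\[
\Big(\frac1\ell\sum_{z<|\fp|\le z_1}\frac{\lambda(\fp)^2}{|\fp|}\big(2-|\fp|^{-s_1}-|\fp|^{-s_2}\big)\Big)^2+O\Big(\frac1\ell\Big)\ll\min(1,\theta^{2/3}T)^{1/2}+\frac1k .
\]
Integrating against $\prod_jN_1^{s_j}ds_j/s_j$ gives $\EE(L_1M_\infty R)^2\ll(\theta^{1/3}+1/k)\cL\ll\cL/k$.

Finally, the same argument without $M$ and $R$ gives
\begin{equation}\label{eq:Tnorm}
\langle T_{N_2}^2\rangle\ll\log X .
\end{equation}
Together with the bound for $L_3$, this shows that $\|L\|_2^2\ll\log X$.
\end{proof}

\section{First moment bound}\label{sec:first}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Put $Q:=MAR$ and $f:=QT_{N_2}$. By Proposition \ref{prop:second} and \eqref{eq:polys},
\begin{equation}\label{eq:L3}
\cS(|L_3Q|)\le(\log X)^{1/2+o(1)}=o(\cL).
\end{equation}
So it suffices to show that $\cS(f)\gg\theta\cL$.

\subsection{Removal of the squarefree condition}

Write $\mu^2(d)=\sum_{\alpha^2\mid d}\mu(\alpha)$, where $\alpha$ runs modulo units, and let $\mu_>(d)$ be the part with $|\alpha|>y$. The divisor bound gives $\langle\mu_>^4\rangle\ll y^{-1/2}$. By H\"older's inequality, \eqref{eq:polys} and \eqref{eq:Tnorm}, we get $\langle\mu_>f\rangle=o(1)$. Hence
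\[
\cS(f)=\sum_{|\alpha|\le y}\frac{\mu(\alpha)}{|\alpha|^2}\,\big\langle f(\alpha^2d)\big\rangle_{X/|\alpha|^2}+o(1).
\]
Removing Euler factors gives $T_N(\alpha^2d)=\sum_{\fm\mid\alpha^2}c(\fm)\chi_d(\fm)T_{N/|\fm|}(d)$, with $\sum_\fm|c(\fm)||\fm|^5\ll|\alpha|^{11}$. So \eqref{eq:T1} applies, with total error $O(y^{12}[Q]X^{-1/2})=o(1)$. The main term of each average is $c_\Psi$ times the expectation of $f$ conditioned on $\bX(\fp)=0$ for all $\fp\mid\alpha$. Taking absolute values of the coefficients shows that this is $O((\log X)^C)$ uniformly in $\alpha$. We may therefore complete the sum over $\alpha$, which gives
\[
\cS(f)=\frac{c_\Psi}{\zeta_K^S(2)}\,\EE^\flat f+o(1).
\]
Here $\EE^\flat$ is defined like $\EE$, but with $\bX(\fp)=0$ having probability $1/(|\fp|+1)$.

\subsection{The main term}

We have $\EE^\flat[\bX(\fl)L_d(s)]=Z(s)H_\fl(s)$, where the Euler product $H_\fl$ is holomorphic and $O(|\fl|)$ for $\Re s\ge-\frac1{10}$. Move the contour defining $T_{N_2}$ to that line. The new integral is $O([Q]N_2^{-1/10})=o(1)$. The residue at $0$ is $c_0\widetilde\EE Q$, where $c_0:=Z(0)H_{\cO}(0)>0$. Here $\widetilde\EE$ refers to the product probability measure obtained from $\EE^\flat$ by weighting the law of $\bX(\fp)$ by the positive function $(1+u_\fp)^{-1}$.

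A direct computation gives $\widetilde\EE\bX(\fp)=\lambda(\fp)|\fp|^{-1/2}(1+O(1/|\fp|))$. Since $(\log X)/y\to0$, it follows that
\[
\widetilde\EE A=(1+o(1))\cA,\qquad\widetilde\EE R=1+o(1).
\]
The bounds \eqref{eq:Minf} also hold for $\EE^\flat$, and $\EE^\flat M_\infty^{-2}\ll(\log y)^C$. So by \eqref{eq:mertens},
\[
\widetilde\EE M=\frac{\EE^\flat[M/M_\infty]}{\EE^\flat[1/M_\infty]}\asymp\exp\Big(-\sum_{|\fp|\le y}\frac{\lambda(\fp)^2-1}{|\fp|}\Big)\asymp1 .
\]
By independence and \eqref{eq:cA}, we conclude that $\widetilde\EE Q\gg\theta\cL$.
\end{proof}

\section{Selmer groups of quadratic twists}

\subsection{The exceptional set}

If $E$ is admissible of type (ii), let $E':=E/\langle(0,0)\rangle$, which is again of type (ii). Otherwise let $E':=E$. Define
\[
V_k:=\{d\in\cF:\text{both $\Sel_{2^k}(E^d)$ and $\Sel_{2^k}(E'^d)$ have an element of order $2^k$}\}.
\]
The group $\Sel_{2^k}$ surjects onto $\Sel_{2^\infty}[2^k]$, and the corank of $\Sel_{2^\infty}$ is an isogeny invariant. Hence $\Sel_{2^\infty}(E^d)$ is finite for $d\in\cF\setminus V_k$.

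\begin{lemma}\label{lem:smith}
For $X$ large in terms of $k$, we have $\cS(\one_{V_k})\ll2^{-k}$.
\end{lemma}

\begin{proof}
Let $r_j(E^d)$ be the largest $r$ such that $(\Z/2^j\Z)^r$ embeds in $\Sel_{2^\infty}(E^d)$. Call $d$ \emph{favored} for $E$ if $\prod_{\fp\mid d}\#E'(K_\fp)[2]\le\prod_{\fp\mid d}\#E(K_\fp)[2]$. Each $d$ is favored for $E$ or for $E'$. Smith \cite[Theorem 2.14 and \S3.1]{SmiII} proves the following for admissible curves. As $d$ runs over the favored elements of $\cF$ with $|d|\le X$ and $X\to\infty$, the law of $(r_j(E^d))_{j\ge1}$ converges in total variation to a Markov chain, in which $r_{j+1}$ is the nullity of a uniformly random alternating $r_j\times r_j$ matrix over $\mathbb F_2$.

For $1\ne d\in\cF$, all places of $S$ split in $K(\sqrt d)$, so $E$ has root number $+1$ over that field. The $2$-parity conjecture holds over quadratic extensions of the field of definition \cite[Corollary 1.6]{DD11}. Thus $E^d$ has even corank. The Cassels--Tate pairing then shows that all $r_j(E^d)$ and $r_j(E'^d)$ are even.

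The kernel of a random alternating matrix has fewer than $2$ non-zero vectors on average, so its nullity is at least $4$ with probability less than $\frac2{15}$. A $2\times2$ alternating matrix vanishes with probability $\frac12$. Therefore $\mathbb P(r_j\ge4)\le4^{1-j}$ and $\mathbb P(r_{j+1}=2)\le\frac12\mathbb P(r_j=2)+4^{1-j}$. This gives $\mathbb P(r_j>0)\ll2^{-j}$.

If $|d|>1$, then inertia at a prime dividing $d$ acts on $E^d[2^\infty]$ through $-1$. So $E^d(K)[2^\infty]$ is killed by $2$, and hence so is the kernel of $\Sel_{2^k}\to\Sel_{2^\infty}$. Thus $d\in V_k$ implies $r_{k-1}>0$ for both curves, and the lemma follows.
\end{proof}

\subsection{Dependence on the prime factors}

The next result holds for any elliptic curve $E$ with good reduction outside $S$.

\begin{prop}\label{prop:arity}
Let $\cP$ be a finite set of primes of $\cO$. There is a map $\mathbf c$ from $\cP^{k+1}$ to a set of size $O_k(1)$, with the bound independent of $\cP$, having the following property. Let $d=u\varpi_{\fq_1}\cdots\varpi_{\fq_n}$, where $u\in\cO^\times$, $n\ge1$, and the $\fq_j\in\cP$ are distinct. Then the class of $d$ in $K_S^\times/K_S^{\times2}$ and the isomorphism class of $\Sel_{2^k}(E^d)$ are determined by $u$, $n$ and the array
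\[
\big(\mathbf c(\fq_{j_0},\dots,\fq_{j_k})\big)_{1\le j_0,\dots,j_k\le n}.
\]
\end{prop}

\begin{proof}
Put $\Sigma:=S\cup\cP$. Let $G_\Sigma$ and $G_S$ be the Galois groups of the maximal extensions of $K$ unramified outside $\Sigma$ and $S$. Let $\Gamma$ be the Galois group over $K$ of the maximal pro-$2$ extension of $K(E[2])$ unramified outside $\Sigma$. The action on $E^d[2^\infty]$ factors through $\Gamma$, and so does every Selmer cocycle. In this proof, ``bounded'' means bounded independently of $\cP$.

\medskip\noindent\emph{Generators.}
For $v\in S$, let $G_v$ be the absolute Galois group of $K_v$, which is topologically finitely generated \cite[Chapter VII]{NSW}. For $\fp\in\cP$, let $G_\fp$ be the tame Galois group of $K_\fp$, generated by a Frobenius lift $\sigma_\fp$ and a generator $\tau_\fp$ of inertia. Fix decomposition maps $G_v\to\Gamma$ for $v\in\Sigma$.

The quotient of $\Gamma$ by the normal closure of the $\tau_\fp$ is the group $\Gamma$ attached to $\cP=\emptyset$, which is finitely generated. Lift a fixed set of its generators to $x_1,\dots,x_m\in\Gamma$, and let $\Gamma'$ be the closed subgroup generated by the $x_j$ and the $\tau_\fp$. Let $\Gamma_2$ be the normal pro-$2$ subgroup of $\Gamma$ fixing $K(E[2])$. Since $\Gamma=\Gamma'\Gamma_2$, every conjugate of $\tau_\fp$ lies in $\Gamma'$ modulo the Frattini subgroup of $\Gamma_2$. So $\Gamma'\cap\Gamma_2$ surjects onto the Frattini quotient of $\Gamma_2$, and $\Gamma'=\Gamma$.

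Let $\bF$ be the free profinite group on the symbols $x_j$ and $\tau_\fp$, and let $\cN:=\ker(\bF\to\Gamma)$. For $v\in\Sigma$, let $\bF_v$ be the free profinite group on fixed generators of $G_v$ (namely $\sigma_\fp,\tau_\fp$ if $v=\fp\in\cP$), and let $\cN_v:=\ker(\bF_v\to G_v)$. Lift $G_v\to\Gamma$ to $\iota_v:\bF_v\to\bF$, with $\iota_\fp(\tau_\fp)=\tau_\fp$.

\medskip\noindent\emph{Relations.}
Let $W$ be a composition factor of $E[2]$, with Cartier dual $W^*$. We claim that the $\bF$-equivariant homomorphisms $\cN\to W$ which vanish on every $\iota_v(\cN_v)$ form a space of bounded dimension.

The transgression of such a homomorphism is a class in $H^2(\Gamma,W)$ which is trivial at every $v\in\Sigma$. The kernel of $G_\Sigma\to\Gamma$ has no quotient of order $2$. Hence inflation to $G_\Sigma$ is injective on $H^2(\Gamma,W)$, and every cocycle $G_\Sigma\to W$ factors through $\Gamma$. So the transgression lies in $\Sha^2(G_\Sigma,W)$. By Poitou--Tate duality \cite[\S VIII.6]{NSW}, this group is dual to $\Sha^1(G_\Sigma,W^*)$, which lies in the fixed finite group $H^1(G_S,W^*)$.

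After passing to a subspace of bounded codimension, our homomorphisms are therefore restrictions of cocycles $c:\bF\to W$. Each $c\circ\iota_\fp$ defines a class in $H^1(K_\fp,W)$. Again by Poitou--Tate duality, the cokernel of
\[
H^1(G_\Sigma,W)\longrightarrow\bigoplus_{\fp\in\cP}H^1(K_\fp,W)/H^1_{\mathrm{ur}}(K_\fp,W)
\]
has order at most $\#H^1(G_S,W^*)$. So on a further subspace of bounded codimension, we may subtract a cocycle of $\Gamma$ to arrange that $c(\tau_\fp)=0$ for all $\fp\in\cP$. This does not change $c|_\cN$, and now $c$ is determined by the $c(x_j)$. The claim follows.

We may thus choose boundedly many elements $n_i\in\cN$ such that, for each $W$, any of these homomorphisms which vanishes at all the $n_i$ is zero. By passing to a simple quotient of the image, the same holds with $E^d[2^k]$ in place of $W$. Consequently, a cocycle $c:\bF\to E^d[2^k]$ factors through $\Gamma$ if and only if it vanishes at every $n_i$ and on every $\iota_v(\cN_v)$.

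\medskip\noindent\emph{Selmer cocycles.}
Identify $E^d[2^{k+1}]$ with the group $E[2^{k+1}]$, the action being multiplied by $\chi_d$. A cocycle $c:\bF\to E^d[2^k]$ is given by arbitrary values at the generators. It comes from a Selmer cocycle if and only if the following hold.
\begin{enumerate}
\item[(a)] $c(\tau_\fp)=0$ for all $\fp\in\cP$ with $\fp\nmid d$.
\item[(b)] For each $\fp\mid d$ there is $P\in E^d[2^{k+1}]$ with $c(\tau_\fp)=-2P$ and $c(\iota_\fp\sigma_\fp)=\sigma_\fp P-P$.
\item[(c)] For $v\in S$, the values of $c\circ\iota_v$ at the generators are those of a Kummer cocycle of $E^d$ over $K_v$.
\item[(d)] $c(n_i)=0$ for all $i$.
\end{enumerate}
Indeed, (a) says that $c$ is unramified at $\fp$. For $\fp\mid d$, the group $E^d(K_\fp)/2^kE^d(K_\fp)$ is generated by $E^d(K_\fp)[2^\infty]$, which is killed by $2$. So (b) is the Kummer condition at $\fp$. Conditions (a)--(c) force $c$ to vanish on every $\iota_v(\cN_v)$, and then (d) makes it factor through $\Gamma$.

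\medskip\noindent\emph{Values of cocycles.}
Fix $w\in\bF$. All the cocycles and modules under consideration factor through one finite quotient of $\bF$, in which $w$ equals a product $g_1\cdots g_l$ of generators. With the untwisted action on the right,
\[
c(w)=\sum_{j=1}^l\chi_d(g_1\cdots g_{j-1})\,g_1\cdots g_{j-1}\,c(g_j).
\]
Let $\epsilon:=(\chi_d(x_j))_j\in\{\pm1\}^m$. We have $\chi_d(\tau_\fp)=-1$ exactly when $\fp\mid d$. So each sign above is a function of $\epsilon$ times $\prod_{\fp\mid d}(1-2e_\fp)$, where $e_\fp\in\{0,1\}$ is the parity of the number of letters $\tau_\fp$ in $g_1\cdots g_{j-1}$. Expand this product modulo $2^k$. For $c$ satisfying (a) we obtain
\[
c(w)=\sum_g\sum_I\mu_\epsilon(w,g,I)\,c(g).
\]
Here $g$ runs over the $x_j$ and the $\tau_\fp$ with $\fp\mid d$, and $I$ runs over sets of at most $k-1$ prime factors of $d$. The endomorphisms $\mu_\epsilon(w,g,I)$ of $E[2^k]$ do not otherwise depend on $d$.

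Now let $\mathbf c(\fq_0,\dots,\fq_k)$ record the following data.
\begin{itemize}
\item The endomorphisms $\mu_\epsilon(w,g,\{\fq_i:i\in I'\})$ for all $\epsilon$, all $I'\subset\{2,\dots,k\}$, all $g\in\{x_1,\dots,x_m,\tau_{\fq_1}\}$, and all $w$ among $\iota_{\fq_0}\sigma_{\fq_0}$, the $n_i$, and the images of the generators of $\bF_v$ for $v\in S$.
\item The class of $\varpi_{\fq_0}$ in $K_S^\times/K_S^{\times2}$, and the action of $\sigma_{\fq_0}$ on $E[2^{k+1}]$.
\item The signs $\chi_{\varpi_{\fq_0}}(x_j)$, $\chi_{\varpi_{\fq_1}}(\sigma_{\fq_0})$, and $\chi_{u'}(\sigma_{\fq_0})$ for $u'\in\cO^\times/\cO^{\times2}$.
\end{itemize}
There are $O_k(1)$ possibilities. Together with $u$ and $n$, the resulting array determines $\epsilon$, the class of $d$ at $S$, and conditions (b)--(d) as conditions on the vector $((c(x_j))_j,(c(\tau_{\fq_j}))_j)\in E[2^k]^{m+n}$. It also determines the subgroup of coboundaries. This proves the proposition.
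\end{proof}

\section{Transference to the amplified measure}\label{sec:transfer}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Let $V$ be the set of $d\in V_k$ with at most $J$ prime factors. The mean of the divisor function gives $\cS(\one_{V_k\setminus V})\ll2^{-J}\log X$. By \eqref{eq:polys}, we may therefore replace $V_k$ by $V$. We have
\[
A(d)^2\le\cA+f(d),\qquad\text{where}\quad f(d):=\sum_{\fa\ne\fa'}\frac{\lambda(\fa)\lambda(\fa')\chi_d(\fa\fa')}{|\fa\fa'|^{1/2}}
\]
and $\fa,\fa'$ run over the ideals appearing in $A$.

\subsection{Extraction of prime factors}

Let $r:=k+2$. Define $Y_0<\dots<Y_r$ by $\log Y_i=(\log y)^{1/2+i/(4r)}$. For $1\le i\le r$, let $\cP_i$ be the set of primes with $Y_{i-1}<|\fp|\le Y_i$, and let $\ell_i:=\sum_{\fp\in\cP_i}1/|\fp|$, which tends to infinity. Put
\[
\Pi(d):=\prod_{i=1}^r\frac{\#\{\fp\in\cP_i:\fp\mid d\}}{\ell_i}=\prod_{i=1}^r\frac1{\ell_i}\sum_{\fp\in\cP_i}\big(1-\chi_d(\fp)^2\big).
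\]
This is a polynomial of size at most $y$, and $\EE(\Pi-1)^2=o(1)$. Its primes do not occur in $A$. By \eqref{eq:short} and Cauchy--Schwarz, $\cS(|\Pi-1|)=o(1)$ and $\cS(A^2|\Pi-1|)=o(\cA)$. Therefore
\[
\cS(A^2\one_V)\le\cA\,\cS(\one_V)+\cS(f\Pi\one_V)+o(\cA).
\]
The first term is $O(\theta^2\cL)$, by \eqref{eq:cA} and Lemma \ref{lem:smith}. It remains to show that
\begin{equation}\label{eq:goal}
\cS(f\Pi\one_V)=o(1).
\end{equation}

Write $d=m\mathbf p$, where $\mathbf p:=\varpi_{\fp_1}\cdots\varpi_{\fp_r}$ and $\fp_i\in\cP_i$. Cover each $\cP_i$ by disjoint dyadic blocks $\cQ_i=\{\fp:P_i<|\fp|\le2P_i\}$, with $Y_0\le P_i\le Y_r$. There are $O_k((\log X)^r)$ choices of blocks. For each choice we have $|m|\asymp_kX'$, where $X':=X/(P_1\cdots P_r)=X^{1-o(1)}$, and the contribution to \eqref{eq:goal} is
\begin{equation}\label{eq:block}
\ll_k\frac1{X'}\sum_{|m|\asymp_kX'}\Big|\Avg_{\fp_i\in\cQ_i}f(m\mathbf p)\,\one_V(m\mathbf p)F\Big(\frac{|m\mathbf p|}X\Big)\prod_{i=1}^r\one_{\cP_i}(\fp_i)\Big|.
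\end{equation}

\subsection{Removal of the Selmer condition}

Fix $m$. We may assume that it is squarefree with at most $J-r$ prime factors, and we may insert the conditions $\fp_i\nmid m$. Apply Proposition \ref{prop:arity} to $E$ and $E'$, with $\cP$ the set of primes of norm at most $2X$. It shows that $\one_V(m\mathbf p)$ is determined by two arrays, which have at most $\exp(O_k(J^{k+1}))$ possible values. Each entry of the arrays involves at most $k+1<r$ of the primes $\fp_i$. Hence the indicator function of any one value of the arrays is a product $b_1\cdots b_r$, where $|b_i|\le1$ and $b_i$ does not depend on $\fp_i$. The one-variable conditions can be absorbed into the $b_i$. So can $F$, after Mellin inversion on the imaginary axis.

By $r$ applications of Cauchy--Schwarz,
\[
\Big|\Avg_{\fp_i\in\cQ_i}f(m\mathbf p)\,b_1\cdots b_r\Big|^{2^r}\le\square(m):=\Avg_{\fp_{i,0},\,\fp_{i,1}\in\cQ_i}\ \prod_{e\in\{0,1\}^r}f\Big(m\prod_{i=1}^r\varpi_{\fp_{i,e_i}}\Big).
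\]
The quantity $\square(m)$ is non-negative for every $m\in\cD$. Choose a weight which majorizes the range of $m$. By H\"older's inequality, \eqref{eq:block} is
\begin{equation}\label{eq:box}
\ll_k\exp(O_k(J^{k+1}))\,\langle\square\rangle_{X'}^{1/2^r}.
\end{equation}

\subsection{The box norm}

As a polynomial in $\chi_m$, the function $\square$ has size $O_k(z^{12\cdot2^r})=O_k(X^{3/4})$. By \eqref{eq:short}, $\langle\square\rangle_{X'}\ll_k\EE\square+X^{-1}$. Put $s_i(\ff):=\Avg_{\fp\in\cQ_i}\chi_{\varpi_\fp}(\ff)$. Expanding the product, and bounding the averages over the $\fp_{i,1}$ trivially, gives
\begin{equation}\label{eq:expand}
\EE\square\le\sum_{(\fa_e,\fa_e')_e}\ \prod_e\frac{|\lambda(\fa_e)\lambda(\fa_e')|}{|\fa_e\fa_e'|^{1/2}}\ \prod_{i=1}^r\Big|s_i\Big(\prod_{e:\,e_i=0}\fa_e\fa_e'\Big)\Big|.
\end{equation}
Here $\fa_e\ne\fa_e'$ for each $e$, and the product of all $2^{r+1}$ ideals is a square. So each prime divides an even number of them. The terms in which some prime divides at least four of them contribute
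\[
\ll_k(\log X)^{O_k(1)}\sum_{|\fp|>y}|\fp|^{-2}\ll(\log X)^{O_k(1)}/y .
\]

In the other terms, each prime that occurs divides exactly two of the ideals. Such a term is determined by the greatest common divisors $\fg$ of the pairs of ideals, and its coefficient is $\prod_\fg\lambda(\fg)^2/|\fg|$. Since $\fa_0\ne\fa_0'$, one of these two ideals has a greatest common divisor $\fg\neq\cO$ with one of $\fa_e,\fa_e'$, for some $e\ne0$. Then $|\fg|>y$. Choose $i$ with $e_i=1$. The argument of $s_i$ in \eqref{eq:expand} is $\fg\ff$, where $\ff$ depends only on the other greatest common divisors. Bound the remaining factors $|s_j|$ by $1$, and apply Cauchy--Schwarz in $\fg$. These terms contribute
\[
\ll_k(\log X)^{O_k(1)}\max_{i,\ff}\Big(\sum_{y<|\fg|\le X}\frac{|s_i(\fg\ff)|^2}{|\fg|}\Big)^{1/2},
\]
where $\fg$ now runs over all ideals. Opening the square, the last sum is at most
\[
\Avg_{\fp,\fp'\in\cQ_i}\Big|\sum_{y<|\fg|\le X}\frac{\chi_{\varpi_\fp\varpi_{\fp'}}(\fg)}{|\fg|}\Big|.
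\]

The pairs $\fp=\fp'$ contribute $O(Y_0^{-1/2}\log X)$. For $\fp\ne\fp'$ we have a non-principal ray class character, whose modulus has norm $O(|\fp\fp'|)=y^{o(1)}$. By the convexity bound, its sum over $|\fg|\le x$ is $O(|\fp\fp'|^Cx^{1-\delta})$ for some $\delta=\delta(K)>0$. So these pairs contribute $O(y^{-\delta/2})$. Altogether,
\[
\langle\square\rangle_{X'}\ll_k(\log X)^{O_k(1)}Y_0^{-1/4}.
\]
Since $\log Y_0=(\log y)^{1/2}$ exceeds every fixed power of $J$, the bound \eqref{eq:box} is smaller than every power of $1/\log X$. This proves \eqref{eq:goal}.
\end{proof}

\section{Final density computation}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Cauchy--Schwarz, Proposition \ref{prop:transfer} and \eqref{eq:polys},
\[
\|AR\one_{V_k}\|_2^2\le\|A\one_{V_k}\|_2\|AR^2\|_2\ll\theta^{3/2}\cL .
\]
Propositions \ref{prop:second} and \ref{prop:transfer}, together with \eqref{eq:L3}, then give
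\begin{align*}
\cS(|LMAR|\one_{V_k})&\le\|L_1MR\|_2\|A\one_{V_k}\|_2+\|L_2M\|_2\|AR\one_{V_k}\|_2+o(\cL)\\
&\ll\big(k^{-1/2}+\theta^{1/20}\big)\theta\cL .
\end{align*}
The implied constants here and in Proposition \ref{prop:first} are independent of $k$. Fix $k$ so large that the left side is at most $\frac12\cS(LMAR)$ for all large $X$.

Let $\mathcal G$ be the set of $d\in\cF\setminus V_k$ with $L(d)\ne0$. By Proposition \ref{prop:first}, H\"older's inequality, Proposition \ref{prop:second} and \eqref{eq:polys},
\[
\theta\cL\ll\cS(|LMAR|\one_{\mathcal G})\le\|L\|_2\|MAR\|_4\,\cS(\one_{\mathcal G})^{1/4}\le(\log X)^{2+o(1)}\cS(\one_{\mathcal G})^{1/4}.
\]
Thus $\cS(\one_{\mathcal G})\ge(\log X)^{-4-o(1)}$. For $d\in\mathcal G$, the value $L(1/2,\pi\otimes\chi_d)$ is non-zero and $\Sel_{2^\infty}(E^d)$ is finite. Distinct $d$ give distinct characters, so the theorem follows on replacing $X$ by $X/2$.
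\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Admissibility and modularity are preserved by quadratic twists. So we may assume that $E$ itself has root number $+1$ and even corank. The representation attached to $E$ is tempered, and Theorem \ref{thm:main} applies to it. If $\Sel_{2^\infty}(E^\chi)$ is finite, then so are $E^\chi(K)$ and $\Sha(E^\chi/K)[2^\infty]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solvable}]
Over $K$, the curve $E$ is admissible of type (i). It is modular by \cite{BCDT} and cyclic base change \cite{Lan}, the base change being cuspidal because $E$ has no complex multiplication. If all quadratic twists of a curve have the same root number, then it has potentially good reduction everywhere \cite[Theorem 1]{DD09}. Since $j(E)$ is not integral, some twist of $E$ over $K$ has root number $+1$.

It remains to check the $2$-parity conjecture for this twist. If $K$ has an automorphism of order $2$, then \cite[Corollary 1.6]{DD11} gives it for $E$ over $K$ and over every quadratic extension of $K$, and hence for every twist. Otherwise $K$ is Galois of odd degree, and so is totally real. In that case the conjecture holds for all curves with non-integral $j$-invariant, by \cite[Theorem 1.7]{DD11}. Now apply Theorem \ref{thm:elliptic}.
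\end{proof}

\begin{thebibliography}{BCDT01}

\bibitem[BDR15]{BDR} M. Bertolini, H. Darmon and V. Rotger, \emph{Beilinson--Flach elements and Euler systems II}, J. Algebraic Geom. \textbf{24} (2015), 569--604.

\bibitem[BSD65]{BSD} B. J. Birch and H. P. F. Swinnerton-Dyer, \emph{Notes on elliptic curves. II}, J. Reine Angew. Math. \textbf{218} (1965), 79--108.

\bibitem[BCDT01]{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. \textbf{14} (2001), 843--939.

\bibitem[BFH90]{BFH} D. Bump, S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990), 543--618.

\bibitem[BT26]{BT} A. Burungale and Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

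\bibitem[CW77]{CW} J. Coates and A. Wiles, \emph{On the conjecture of Birch and Swinnerton-Dyer}, Invent. Math. \textbf{39} (1977), 223--251.

\bibitem[DD09]{DD09} T. Dokchitser and V. Dokchitser, \emph{Elliptic curves with all quadratic twists of positive rank}, Acta Arith. \textbf{137} (2009), 193--197.

\bibitem[DD11]{DD11} T. Dokchitser and V. Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. Reine Angew. Math. \textbf{658} (2011), 39--64.

\bibitem[FH95]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. (2) \textbf{142} (1995), 385--423.

\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 471--542.

\bibitem[Gow07]{Gow} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. (2) \textbf{166} (2007), 897--946.

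\bibitem[GT08]{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. (2) \textbf{167} (2008), 481--547.

\bibitem[HT25]{HT} G. Harcos and J. Thorner, \emph{A new zero-free region for Rankin--Selberg $L$-functions}, J. Reine Angew. Math. \textbf{822} (2025); arXiv:2303.16889.

\bibitem[HB95]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem[Koc02]{Koc} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem[Kol88]{Kol} V. A. Kolyvagin, \emph{Finiteness of $E(\Q)$ and $\Sha(E,\Q)$ for a subclass of Weil curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{52} (1988), 522--540.

\bibitem[Lan80]{Lan} R. P. Langlands, \emph{Base change for $\mathrm{GL}(2)$}, Ann. of Math. Studies 96, Princeton University Press, 1980.

\bibitem[Li24]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{237} (2024), 697--733.

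\bibitem[LZ21]{LZ} D. Loeffler and S. L. Zerbes, \emph{On the Birch--Swinnerton-Dyer conjecture for modular abelian surfaces}, preprint, 2021.

\bibitem[MR10]{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.

\bibitem[Mor04]{Mor} M. Morishita, \emph{Milnor invariants and Massey products for prime numbers}, Compos. Math. \textbf{140} (2004), 69--83.

\bibitem[MM91]{MM} M. R. Murty and V. K. Murty, \emph{Mean values of derivatives of modular $L$-series}, Ann. of Math. (2) \textbf{133} (1991), 447--475.

\bibitem[Nek12]{Nek} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012), 588--668.

\bibitem[NSW08]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

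\bibitem[Ope26]{OAI} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[RS15]{RaS} M. Radziwi\l\l{} and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015), 1029--1068.

\bibitem[RS05]{RuS} Z. Rudnick and K. Soundararajan, \emph{Lower bounds for moments of $L$-functions}, Proc. Natl. Acad. Sci. USA \textbf{102} (2005), 6837--6838.

\bibitem[Smi26a]{SmiI} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, J. Amer. Math. Soc. \textbf{39} (2026), 1--72.

\bibitem[Smi26b]{SmiII} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, J. Amer. Math. Soc. \textbf{39} (2026), 453--514.

\bibitem[Sou00]{Sou} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. (2) \textbf{152} (2000), 447--488.

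\bibitem[SY10]{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. \textbf{12} (2010), 1097--1116.

\bibitem[Wei64]{Wei} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\bibitem[Zha01]{Zha} S. Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. (2) \textbf{153} (2001), 27--147.

\end{thebibliography}

\end{document}
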